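\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\go}{G^{(0)}}
\newcommand{\ho}{H^{(0)}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\begin{document}

\title[Rigidity of Steinberg algebras]
{Rigidity of Steinberg algebras of aperiodic subshifts, with applications to Cantor minimal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
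We ask whether an ample groupoid can be recovered from its Steinberg algebra when no diagonal, grading, involution or norm is given. Let $G$ be the groupoid of an aperiodic $\Z^d$-subshift, let $H$ be any principal ample groupoid, and take coefficients in a commutative ring of characteristic zero. We prove that the Steinberg algebras of $G$ and $H$ are isomorphic if and only if $G$ and $H$ are isomorphic, and are Morita equivalent if and only if $G$ and $H$ are equivalent. Over a field, every isomorphism preserves the diagonals up to an inner automorphism. In particular, the algebra of an infinite minimal $\Z$-subshift is a complete invariant for flip conjugacy.
\end{abstract}

\maketitle

\section{Introduction}

Steinberg algebras were introduced in \cite{St10} and \cite{CFST} as algebraic counterparts of Renault's groupoid $C^*$-algebras. A basic question about them is how much of the groupoid can be read off from the algebra. Ideals give a first answer. Clark, Edie-Michell, an Huef and Sims described the ideals of the Steinberg algebra of a strongly effective groupoid over any commutative ring \cite{CEHS}. Over a field, the ideals correspond to the open invariant subsets of the unit space, so the algebra remembers the lattice of these subsets. For a minimal groupoid this lattice has two elements. One would like to know whether the algebra remembers the groupoid itself.

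Many theorems recover a groupoid from an algebra, but they start from more than the algebra. Following Renault's theorem on Cartan subalgebras \cite{Re08}, the reconstruction theorems of \cite{ABHS, CR, St19} assume that the diagonal subalgebra is given. Carlsen uses the involution of a Leavitt path algebra over $\Z$ \cite{Ca}. Choi, Gardella and Thiel use the norm of an $L^p$-completion \cite{CGT}, and Bilich and Dor-On have recently recovered a shift of finite type from a Leavitt path algebra together with its grading \cite{BD}. For AF groupoids no extra data are needed, because the dimension group is a complete invariant \cite{El, Kr}. Beyond this case, we know of no earlier theorem that recovers a groupoid with Cantor unit space from its Steinberg algebra alone.

Here we prove such a theorem for the groupoid $G_X$ of every aperiodic $\Z^d$-subshift $X$. Up to equivalence, these include the groupoids of aperiodic tilings of finite local complexity. Our main result, Theorem~\ref{thm:main}, says that if $R$ is a commutative ring of characteristic zero and $H$ is \emph{any} principal ample groupoid, then
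\[
A_R(H)\cong A_R(G_X)\quad\Longleftrightarrow\quad H\cong G_X,
\]
and that the two algebras are Morita equivalent exactly when the two groupoids are equivalent. We do not assume that $X$ is minimal, or that $H$ is amenable, or that $H$ comes from a group action.

The corresponding statement for $C^*$-algebras is far from true. The $C^*$-algebra of a Cantor minimal system remembers only its strong orbit equivalence class \cite{GPS95}, and does not even determine the entropy. Our theorem is closer to the $W^*$-superrigidity theorems for actions of certain nonamenable groups \cite{PV}, even though $G_X$ is amenable.

The proof shows that the diagonal of $A_K(H)$ can be conjugated to a standard one, where $K$ is a field of characteristic zero. In Section~\ref{sec:der} we prove that every derivation of $A_K(H)$ agrees on the diagonal with an inner derivation. We transfer this property from $G_X$ to the unknown groupoid $H$ by letting derivations act on Hochschild homology and using Poincar\'e duality for $\Z^d$.

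In Section~\ref{sec:bounded} we apply this to the derivations that come from the $\Z^d$-grading of $A_K(G_X)$. The homogeneous components of a diagonal element of $A_K(H)$ then satisfy a differential equation. This makes them decay faster than exponentially in every archimedean absolute value, while they grow at most exponentially in the other absolute values. The product formula forces them to vanish outside a fixed range of degrees. This use of the product formula is modelled on the rationality criterion of Borel and Dwork \cite{Dw}.

In Section~\ref{sec:main} we turn the bound on degrees into a conjugacy, by an algebraic version of Popa's argument for conjugating Cartan subalgebras \cite[Theorem~A.1]{Po}, and we prove the main theorem. Section~\ref{sec:apps} draws consequences for $C^*$-algebras, automorphism groups and Cantor minimal systems. It ends with two examples and a remark on the cases that our methods leave open.

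\section{Preliminaries}\label{sec:prelims}

Our conventions for groupoids follow \cite{CEHS}. An ample groupoid $G$ is \emph{principal} if $\gamma\mapsto(r(\gamma),s(\gamma))$ is injective. A principal ample groupoid is Hausdorff and strongly effective. For a commutative ring $R$ with identity, the \emph{Steinberg algebra} $A_R(G)$ consists of the locally constant, compactly supported functions $G\to R$ under convolution. It is spanned by the characteristic functions $1_S$ of compact open bisections, and $1_S1_T=1_{ST}$. Its \emph{diagonal} is $D_R(G):=A_R(\go)$. The algebra is unital if and only if $\go$ is compact. Homomorphisms, derivations and Morita contexts are linear over the coefficient ring unless we say otherwise. We write $\ad a$ for the inner derivation $f\mapsto[a,f]$.

Let $\Rr_k$ be the full equivalence relation on $\{1,\dots,k\}$, so that $A_R(G\times\Rr_k)=M_k(A_R(G))$. We use two facts about equivalence of groupoids. If an open set $U\subseteq\go$ meets every orbit, then $G|_U$ is equivalent to $G$ \cite[Lemma~6.1]{CS}; in particular, $G\times\Rr_k$ is equivalent to $G$. Equivalent ample Hausdorff groupoids have Morita equivalent Steinberg algebras \cite[Theorem~5.1]{CS}.

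Let $d\ge1$. A \emph{$\Z^d$-subshift} is a nonempty closed shift-invariant set $X\subseteq\mathcal A^{\Z^d}$, where $\mathcal A$ is finite. It is \emph{aperiodic} if the shift action is free. Its groupoid is $G_X=\Z^d\times X$, with $s(g,x)=x$ and $r(g,x)=gx$, and $G_X$ is principal when $X$ is aperiodic. Put $t_g=1_{\{g\}\times X}$. Then
\[
A_R(G_X)=\bigoplus_{g\in\Z^d}D_R(G_X)\,t_g
\]
is $\Z^d$-graded. Let $e_1,\dots,e_d$ be the standard basis of $\Z^d$. Over every coefficient ring, $A_R(G_X)$ is generated by the finite set consisting of the $t_{\pm e_i}$ and the characteristic functions of the sets $\{x:x_0=a\}$, $a\in\mathcal A$.

Let $M$ be a unital algebra. If $\delta$ is a derivation of $M$ and $p_1,\dots,p_l$ are orthogonal idempotents with sum $1$, then the Leibniz rule gives
\begin{equation}\label{eq:idem}
\delta(p_j)=[a,p_j]\ \text{ for all $j$,}\quad\text{where } a=\sum_i\delta(p_i)p_i.
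\end{equation}
An idempotent $e\in M$ is \emph{full} if $MeM=M$. A unital algebra is Morita equivalent to $M$ if and only if it is isomorphic to $eM_n(M)e$ for some $n$ and some full idempotent $e\in M_n(M)$. Given a full idempotent $e\in M$, we can write $1=\sum_{j=1}^kx_jy_j$ with $x_1=y_1=e$, and with $x_j\in(1-e)Me$ and $y_j\in eM(1-e)$ for $j\ge2$. Then
\begin{equation}\label{eq:rho}
\rho:M\to M_k(eMe),\qquad \rho(a)=(y_iax_j)_{i,j},
\end{equation}
is an injective homomorphism, and $\rho(a)=a\oplus0$ for $a\in eMe$.

A \emph{partition} is always a finite partition into compact open sets. A partition $\Pp$ of $\go$ \emph{separates} a set $C\subseteq G$ if $UCU\subseteq\go$ for every $U\in\Pp$. Every refinement of $\Pp$ then separates $C$. From now on, $K$ is a field.

\begin{lemma}\label{lem:separate}
Let $G$ be a principal ample groupoid with compact unit space. Every compact subset of $G$ is separated by some partition of $\go$, and $D_K(G)$ is a maximal abelian subalgebra of $A_K(G)$.
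\end{lemma}

\begin{proof}
If $C$ is compact, then $(r,s)(C\setminus\go)$ is a compact subset of $\go\times\go$ that misses the diagonal. So it misses $\bigcup_{U\in\Pp}U\times U$ for some partition $\Pp$. If $a$ commutes with $D_K(G)$ and $\Pp$ separates $\supp a$, then $a=\sum_{U\in\Pp}1_Ua1_U\in D_K(G)$.
\end{proof}

The next lemma is the easiest case of the reconstruction theorems in \cite{ABHS, St19}. We include a proof because we need the form of the isomorphism.

\begin{lemma}\label{lem:diag}
Let $G$ and $H$ be principal ample groupoids with compact unit spaces, and let $\phi:A_K(H)\to A_K(G)$ be an isomorphism with $\phi(D_K(H))=D_K(G)$. There are an isomorphism $h:H\to G$ of topological groupoids and a locally constant cocycle $c:H\to K^\times$ such that $\phi(f)(h(\gamma))=c(\gamma)f(\gamma)$ for all $f$ and $\gamma$.
\end{lemma}

\begin{proof}
By Stone duality, there is a homeomorphism $h:\ho\to\go$ with $\phi(1_U)=1_{h(U)}$ for compact open $U\subseteq\ho$. Let $S\subseteq H$ be a compact open bisection. Applying $\phi$ to the identities $1_S1_U=1_{SUS^{-1}}1_S$ shows that every arrow in $\supp\phi(1_S)$ goes from $h(s(\gamma))$ to $h(r(\gamma))$ for some $\gamma\in S$. Each $\gamma\in S$ occurs, because $\phi(1_{S^{-1}})\phi(1_S)=1_{h(s(S))}$. Since $G$ is principal, $h$ extends uniquely to a homomorphism $H\to G$, and $h(S)=\supp\phi(1_S)$ is open. The same construction for $\phi^{-1}$ gives an inverse for $h$ that is also open. Finally, $c(\gamma):=\phi(1_S)(h(\gamma))$ does not depend on the choice of $S\ni\gamma$, and has the stated properties.
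\end{proof}

\section{Derivations}\label{sec:der}

In this section, $X$ is an aperiodic $\Z^d$-subshift and $H$ is a principal ample groupoid with compact unit space. The field $K$ can have any characteristic. Our goal is the following theorem.

\begin{thm}\label{thm:der}
Suppose that $A_K(H)$ is Morita equivalent to $A_K(G_X)$, and let $\delta$ be a derivation of $A_K(H)$. Then there exists $b\in A_K(H)$ such that $\delta(f)=[b,f]$ for all $f\in D_K(H)$.
\end{thm}

The proof takes four lemmas. The first splits off the part of a derivation that comes from a cocycle.

\begin{lemma}\label{lem:cocycle}
Let $\delta$ be a derivation of $A_K(H)$. There is a locally constant cocycle $c_\delta:H\to K$ such that $c_\delta(\gamma)=\delta(1_S)(\gamma)$ for every compact open bisection $S$ and every $\gamma\in S$. Conversely, if $c:H\to K$ is a locally constant cocycle, then pointwise multiplication by $c$ is a derivation $\delta_c$ that vanishes on $D_K(H)$ and has cocycle $c$.
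\end{lemma}

\begin{proof}
For compact open $U\subseteq\ho$, the identity $\delta(1_U)=\delta(1_U)1_U+1_U\delta(1_U)$ shows that $\delta(1_U)$ vanishes on $\ho$. If $S$ and $T$ are compact open bisections, and $\alpha\in S$ and $\beta\in T$ are composable, then
\[
\delta(1_{ST})(\alpha\beta)=\delta(1_S)(\alpha)+\delta(1_T)(\beta).
\]
Taking $T\subseteq\ho$ shows that $\delta(1_S)(\alpha)$ is unchanged when we shrink $S$ around $\alpha$. So $c_\delta$ is well defined and locally constant, and the displayed formula says that it is a cocycle. The converse is a direct calculation.
\end{proof}

The cocycle of $\ad a$ is $\gamma\mapsto a(r(\gamma))-a(s(\gamma))$. A derivation whose cocycle is zero need not be inner, but it can be matched by inner derivations on compact sets.

\begin{lemma}\label{lem:local}
Let $\partial$ be a derivation of $A_K(H)$ with $c_\partial=0$. For every finite set $F\subseteq A_K(H)$ and compact set $C\subseteq H$, there exists $a\in A_K(H)$ such that $(\partial-\ad a)(f)$ vanishes on $C$ for all $f\in F$.
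\end{lemma}

\begin{proof}
By linearity, we may assume that $F=\{1_{S_1},\dots,1_{S_l}\}$, where the $S_i$ are compact open bisections. Cutting the $S_i$ into smaller pieces with Lemma~\ref{lem:separate}, we may also assume that
\[
s(S_i)\,(S_i^{-1}C)\,s(S_i)\subseteq\ho\quad\text{for all $i$.}
\]
Choose a partition $\Pp$ of $\ho$ such that each $s(S_i)$ and each $r(S_i)$ is a union of members of $\Pp$. Put $a=\sum_{U\in\Pp}\partial(1_U)1_U$ and $\partial'=\partial-\ad a$. Since $a$ vanishes on $\ho$, we have $c_{\partial'}=0$. By \eqref{eq:idem}, $\partial'(1_U)=0$ for $U\in\Pp$, and hence
\[
\partial'(1_{S_i})=1_{r(S_i)}\,\partial'(1_{S_i})\,1_{s(S_i)}.
\]
Suppose that this function is nonzero at $\gamma\in C$. Then $s(\gamma)\in s(S_i)$, and $r(\gamma)=r(\alpha)$ for some $\alpha\in S_i$. So $\alpha^{-1}\gamma\in s(S_i)(S_i^{-1}C)s(S_i)$ is a unit, and $\gamma\in S_i$. But then $\partial'(1_{S_i})(\gamma)=c_{\partial'}(\gamma)=0$, which is a contradiction.
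\end{proof}

We now recall what we need about Hochschild homology; see \cite[\S1.2 and \S4.1]{Lo}. For a unital $K$-algebra $B$, let $C_n(B)=B^{\otimes(n+1)}$ be the Hochschild complex and $HH_n(B)$ its homology. A derivation $\partial$ of $B$ acts by the cap product
\[
i_\partial(a_0\otimes\dots\otimes a_n)=a_0\partial(a_1)\otimes a_2\otimes\dots\otimes a_n.
\]
This induces a map $i_\partial:HH_n(B)\to HH_{n-1}(B)$, which is zero when $\partial$ is inner.

For $B=A_K(H)$, the space $C_n(B)$ consists of the locally constant, compactly supported functions on the Cartesian product $H^{n+1}$. Let $H^c_n$ be the closed set of all $(\gamma_0,\dots,\gamma_n)$ such that $s(\gamma_i)=r(\gamma_{i+1})$ for all $i$ modulo $n+1$. Since $H$ is principal, $\gamma_0\cdots\gamma_n$ is a unit for every such tuple. Restriction of functions to $H^c_n$ maps $C_*(B)$ onto a quotient complex, and this map $\chi$ is a quasi-isomorphism (see also \cite{ACM}). Indeed, for a partition $\Pp$ of $\ho$, the span of $\{1_U:U\in\Pp\}$ is a separable subalgebra. So the quotient map from $C_*(B)$ to the Hochschild complex relative to this subalgebra is a quasi-isomorphism \cite[Theorem~1.2.13]{Lo}. That quotient map is restriction to the tuples for which each pair $s(\gamma_i),r(\gamma_{i+1})$ lies in a single member of $\Pp$, and $\chi$ is the direct limit of these maps.

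\begin{lemma}\label{lem:capzero}
If $\partial$ is a derivation of $A_K(H)$ with $c_\partial=0$, then $i_\partial$ is zero on $HH_n(A_K(H))$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $\omega$ be an $n$-cycle. Write it as a finite sum of tensors $a_0\otimes\dots\otimes a_n$, and let $C_0$ be a compact set containing the supports of all the factors. Let $C$ be the product of $n$ copies of $C_0^{-1}$. Lemma~\ref{lem:local} gives $a$ such that $\partial'=\partial-\ad a$ sends each factor $a_1$ to a function that vanishes on $C$. Every value of $\chi(i_{\partial'}\omega)$ is a sum of terms
\[
a_0(\gamma_0)\,\partial'(a_1)(\gamma_1)\,a_2(\gamma_2)\cdots a_n(\gamma_n)
\]
in which $\gamma_0\cdots\gamma_n$ is a unit. If $\gamma_i\in C_0$ for all $i\ne1$, then $\gamma_1=\gamma_0^{-1}\gamma_n^{-1}\cdots\gamma_2^{-1}\in C$. So every term is zero. Thus $i_{\partial'}\omega$ is a boundary, and hence so is $i_\partial\omega$.
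\end{proof}

For a subshift, the cap product detects every outer derivation.

\begin{lemma}\label{lem:duality}
Let $\partial$ be a derivation of $A_K(G_X)$. If $i_\partial$ is zero on $HH_d(A_K(G_X))$, then $\partial$ is inner.
\end{lemma}

\begin{proof}
Write $A=A_K(G_X)$ and $D=D_K(G_X)$. Since $A$ is finitely generated, $\partial$ is a finite sum of derivations $\partial_g$, where $\partial_g$ is homogeneous of degree $g\in\Z^d$.

We claim that $\partial_g$ is inner for $g\ne0$. Choose a partition $\Pp$ of $X$ that separates $\{g\}\times X$. An element $a\in Dt_g$ that commutes with every $1_U$, $U\in\Pp$, satisfies $a=\sum_U1_Ua1_U=0$. By \eqref{eq:idem}, we can subtract an inner derivation of degree $g$ from $\partial_g$ to obtain a derivation $\partial'$ with $\partial'(1_U)=0$ for $U\in\Pp$. For $f\in D$, the element $\partial'(f)\in Dt_g$ commutes with every $1_U$, and so is zero. It follows that $t_h^{-1}\partial'(t_h)\in Dt_g$ commutes with $D$, and so it is zero too. Thus $\partial'=0$, as claimed.

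We may therefore assume that $\partial$ has degree zero. Then $\partial$ restricts to a derivation of $D$, and this restriction is zero because $D$ is commutative and spanned by idempotents. Moreover $\partial(t_g)=k(g)t_g$, where $k:\Z^d\to D$ is a $1$-cocycle for the action $g\cdot f=t_gft_{-g}$. For $f\in D$ and $g_1,\dots,g_n\in\Z^d$, put
\[
f[g_1|\cdots|g_n]:=t_{-(g_1+\dots+g_n)}f\otimes t_{g_1}\otimes\dots\otimes t_{g_n}.
\]
These elements span a subcomplex of $C_*(A)$, and this subcomplex is the bar complex for $H_*(\Z^d,D)$. The map $\chi$ restricts to an isomorphism on it, so $H_*(\Z^d,D)$ embeds in $HH_*(A)$. We have
\[
i_\partial\big(1[g_1|\cdots|g_n]\big)=\big((-g_1)\cdot k(g_1)\big)[g_2|\cdots|g_n],
\]
and up to sign this is the cap product with $k$ in group homology. Apply this to the fundamental cycle $\omega=\sum_\pi\operatorname{sgn}(\pi)\,1[e_{\pi(1)}|\cdots|e_{\pi(d)}]$ of $\Z^d$. By hypothesis, the cap product of $[\omega]$ and $[k]$ is zero. Poincar\'e duality for $\Z^d$ says that cap product with $[\omega]$ is an isomorphism $H^1(\Z^d,D)\to H_{d-1}(\Z^d,D)$ \cite[\S VIII.10]{Br}. So there exists $f\in D$ with $k(g)=f-g\cdot f$ for all $g$, and then $\partial=\ad f$.
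\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:der}]
Let $\partial=\delta-\delta_{c_\delta}$. Then $c_\partial=0$, and $\partial$ agrees with $\delta$ on the diagonal. So it suffices to show that $\partial$ is inner.

Choose $m$ and a full idempotent $e$ in $M:=M_m(A_K(H))$ with $eMe\cong A_K(G_X)$. Applying $\partial$ to each entry gives a derivation $\partial_m$ of $M=A_K(H\times\Rr_m)$ whose cocycle is zero. By Lemma~\ref{lem:capzero}, $i_{\partial_m}$ is zero on $HH_d(M)$. By \eqref{eq:idem}, there is a derivation $\partial'$ that differs from $\partial_m$ by an inner one and satisfies $\partial'(e)=0$. Then $\partial'$ preserves $eMe$, and the inclusion $C_*(eMe)\to C_*(M)$ commutes with $i_{\partial'}$. This inclusion is injective on homology, because the map induced by \eqref{eq:rho}, followed by the generalised trace \cite[\S1.2]{Lo}, is a left inverse. So $i_{\partial'}$ is zero on $HH_d(eMe)$, and Lemma~\ref{lem:duality} shows that $\partial'|_{eMe}$ is inner. After subtracting another inner derivation, we may assume that $\partial'$ vanishes on $eMe$.

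Take $x_j$ and $y_j$ as in \eqref{eq:rho}, and put $a=\sum_j\partial'(x_j)y_j=-\sum_jx_j\partial'(y_j)$. For $x\in Me$ and $y\in eM$, we have $x=\sum_jx_j(y_jx)$ and $y=\sum_j(yx_j)y_j$. So $\partial'(x)=ax$ and $\partial'(y)=-ya$. The products $xy$ span $M$, and hence $\partial'=\ad a$. Thus $\partial_m$ is inner, and comparing $(1,1)$ entries shows that $\partial$ is inner.
\end{proof}

\section{Supports of diagonal elements}\label{sec:bounded}

We keep $X$ and $H$ as in Section~\ref{sec:der}, and now assume that $K$ has characteristic zero.

\begin{thm}\label{thm:bounded}
Let $e$ be a full idempotent in $A_K(G_X\times\Rr_n)$, and let
\[
\phi:A_K(H)\to eA_K(G_X\times\Rr_n)e
\]
be an isomorphism. Then there is a compact set $C\subseteq G_X\times\Rr_n$ such that $\supp\phi(f)\subseteq C$ for all $f\in D_K(H)$.
\end{thm}

We need two lemmas. Together they allow us to treat the whole diagonal with one set of arithmetic estimates.

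\begin{lemma}\label{lem:span}
Suppose that $A_K(H)$ is finitely generated. There is a finite set $\mathcal S$ of compact open bisections such that $D_K(H)$ is spanned by functions $1_U$, where $U\subseteq\ho$ is a product of members of $\mathcal S$.
\end{lemma}

\begin{proof}
Choose $\mathcal S$ finite, closed under inverses and containing $\ho$, so that the functions $1_S$, $S\in\mathcal S$, generate $A_K(H)$. Define $\epsilon:A_K(H)\to D_K(H)$ by $\epsilon(f)(x)=\sum_{s(\gamma)=x}f(\gamma)$. This linear map is the identity on $D_K(H)$, and $\epsilon(1_T)=1_{T^{-1}T}$ for every compact open bisection $T$. The $1_T$, with $T$ a product of members of $\mathcal S$, span $A_K(H)$. So the corresponding $1_{T^{-1}T}$ span $D_K(H)$.
\end{proof}

Let $p$ be a prime or $\infty$. We write $w\mid p$ if $w$ is an absolute value on $\overline\Q$ that extends the usual absolute value $|\cdot|_p$ on $\Q$. The product formula, applied to the norm of a nonzero algebraic number $\alpha$, gives
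\begin{equation}\label{eq:product}
\prod_{p\le\infty}\ \max_{w\mid p}|\alpha|_w\ge1.
\end{equation}

\begin{lemma}\label{lem:special}
Let $\Lambda$ be a finitely generated subring of $K$. There are an integer $N\ge1$ and a set $\Sigma$ of ring homomorphisms $\Lambda\to\overline\Q$ such that
\begin{enumerate}
\item\label{it:nonzero} for each nonzero $\lambda\in\Lambda$, there exists $\sigma\in\Sigma$ with $\sigma(\lambda)\ne0$;
\item\label{it:good} if $p$ is a prime not dividing $N$ and $w\mid p$, then $|\sigma(\lambda)|_w\le1$ for all $\sigma\in\Sigma$ and $\lambda\in\Lambda$; and
\item\label{it:bad} for each $\lambda\in\Lambda$, the numbers $|\sigma(\lambda)|_w$ are bounded independently of $\sigma\in\Sigma$, of $p\le\infty$ and of $w\mid p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Noether normalisation, there are $N\ge1$ and algebraically independent $\tau_1,\dots,\tau_l\in\Lambda$ such that $\Lambda[1/N]$ is integral over $\Z[1/N][\tau_1,\dots,\tau_l]$. Let $\Sigma$ consist of the homomorphisms $\Lambda\to\overline\Q$ that send each $\tau_i$ to a root of unity. Each $\lambda\in\Lambda$ is a root of a monic polynomial with coefficients in $\Z[1/N][\tau_1,\dots,\tau_l]$, and this gives \eqref{it:good} and \eqref{it:bad}. If $\lambda\ne0$, we may assume that the constant coefficient is nonzero. Some tuple of roots of unity is not a zero of that coefficient. By integrality, evaluation at this tuple extends to some $\sigma\in\Sigma$, and $\sigma(\lambda)\ne0$.
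\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Write $M=M_n(A_K(G_X))$, and use $\phi$ to identify $A_K(H)$ with $eMe$. Fix one of the $d$ coordinates of $\Z^d$, and grade $M$ by $\Z$ using that coordinate. We write $a_j$ for the component of degree $j$ of $a\in M$. It suffices to show that there exists $m_0$ such that $f_j=0$ whenever $f\in D_K(H)$ and $|j|>m_0$.

Let $\delta$ be the derivation $a\mapsto\sum_jja_j$ of $M$. By \eqref{eq:idem}, $\delta$ differs by an inner derivation from one that kills $e$, and so preserves $eMe$. Thus Theorem~\ref{thm:der} gives $b\in M$ such that
\begin{equation}\label{eq:b}
\delta(f)=[b,f]\quad\text{for all }f\in D_K(H).
\end{equation}
Choose $\ell\ge1$ such that $b_i=0$ for $|i|>\ell$.

Let $\rho:M\to M_k(eMe)=A_K(H\times\Rr_k)$ be the homomorphism \eqref{eq:rho}. If $a$ runs through a finite generating set for $M$ that contains $1$, then the entries of the matrices $\rho(a)$ generate $eMe$. So Lemma~\ref{lem:span} applies, and gives a finite set $\mathcal S$. Choose a finitely generated subring $\Lambda\subseteq K$ such that $M_\Lambda:=M_n(A_\Lambda(G_X))$ contains $b$ and all $1_S$ with $S\in\mathcal S$, and such that
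\[
\rho(M_\Lambda)\subseteq A_\Lambda(H\times\Rr_k).
\]
The last condition can be met because $M_\Lambda$ is generated over $\Lambda$ by a finite set that does not depend on $\Lambda$. Take $N$ and $\Sigma$ from Lemma~\ref{lem:special}.

For $\sigma\in\Sigma$, an absolute value $w\mid p$, and $a\in M_\Lambda$, define
\[
\|a\|_{\sigma,w}=
\begin{cases}
\displaystyle\sup_{x}\sum_{s(\gamma)=x}\big|\sigma(\rho(a)(\gamma))\big|_w&\text{if }p=\infty,\\[3ex]
\displaystyle\sup_{\gamma}\big|\sigma(\rho(a)(\gamma))\big|_w&\text{if }p<\infty,
\end{cases}
\]
where $\gamma$ ranges over $H\times\Rr_k$ and $x$ over its units. These seminorms are submultiplicative, and they are ultrametric when $p<\infty$. Each $\rho(b_i)$ is a finite $\Lambda$-linear combination of characteristic functions of bisections. So Lemma~\ref{lem:special}\eqref{it:bad} gives a constant $\beta\ge1$ such that
\[
\sum_i\|b_i\|_{\sigma,w}\le\beta\quad\text{for all $\sigma$ and $w$.}
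\]

Now let $f=1_U\ne0$ be one of the spanning functions of Lemma~\ref{lem:span}. Then $f\in M_\Lambda$, and so each $f_j\in M_\Lambda$. Since $\rho(f)=f\oplus0$ is the characteristic function of a set of units, $\|f\|_{\sigma,w}\le1$ for all $\sigma$ and $w$. Choose $j_0$ with $f_{j_0}\ne0$ and $m:=|j_0|$ as large as possible. We will bound $m$ independently of $f$, and we may assume that $m\ge1$.

First suppose that $w\mid\infty$. Use $w$ to embed $\overline\Q$ in $\C$, and apply $\sigma\circ\rho$ to regard elements of $M_\Lambda$ as elements of $A_\C(H\times\Rr_k)$, normed as above. Consider the Laurent polynomials $F(z)=\sum_jz^jf_j$ and $b(z)=\sum_iz^ib_i$. Comparing homogeneous components in \eqref{eq:b} gives
\[
zF'(z)=[b(z),F(z)],\qquad F(1)=f.
\]
We have $\|b(z)\|\le\beta\max\{|z|,|z|^{-1}\}^\ell$. Gr\"onwall's inequality along the unit circle gives $\|F(z)\|\le\exp(2\pi\beta)$ for $|z|=1$. Applying it again along rays, we obtain
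\[
\|F(z)\|\le\exp(2\pi\beta+2\beta T^\ell)\quad\text{for $T\ge1$ and $|z|=T^{\pm1}$.}
\]
Take $T=m^{1/\ell}$. Cauchy's estimate, on the circle $|z|=T$ if $j_0>0$ and on $|z|=T^{-1}$ if $j_0<0$, gives
\begin{equation}\label{eq:arch}
\|f_{j_0}\|_{\sigma,w}\le\exp(2\pi\beta+2\beta m)\,m^{-m/\ell}.
\end{equation}

Next suppose that $w\mid p$ with $p$ a prime dividing $N$. Since $f_j=0$ for $|j|>m$, we have
\[
\prod_{|j|\le m,\ j\ne j_0}(\delta-j)\,f=\pm(2m)!\,f_{j_0}.
\]
We also have $\delta(f)=\sum_i[b_i,f]$, and $\delta([b_i,a])=i[b_i,a]+[b_i,\delta(a)]$ for all $a\in M$. So the left-hand side is an integer combination of iterated commutators $[b_{i_1},[\dots,[b_{i_q},f]\dots]]$ with $0\le q\le2m$. Its seminorm is therefore at most $\beta^{2m}$. Since $|(2m)!|_p\ge p^{-2m}$, we get
\begin{equation}\label{eq:padic}
\|f_{j_0}\|_{\sigma,w}\le(p\beta)^{2m}.
\end{equation}

Since $\rho$ is injective, $\rho(f_{j_0})$ takes a nonzero value $\lambda\in\Lambda$. Choose $\sigma\in\Sigma$ with $\sigma(\lambda)\ne0$, and apply \eqref{eq:product} to $\sigma(\lambda)$. We use \eqref{eq:arch} at $\infty$, \eqref{eq:padic} at the primes dividing $N$, and Lemma~\ref{lem:special}\eqref{it:good} at the other primes. This gives
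\[
1\le\exp(2\pi\beta)\Big(\exp(2\beta)\prod_{p\mid N}(p\beta)^2\Big)^m m^{-m/\ell}.
\]
The right-hand side tends to $0$ as $m\to\infty$, and $\beta$, $\ell$ and $N$ do not depend on $f$. So $m$ is bounded independently of $f$. These functions $f$ span $D_K(H)$, and the theorem follows.
\end{proof}

\section{Recovering the groupoid}\label{sec:main}

We can now state our main theorem. A ring has \emph{characteristic zero} if its identity has infinite additive order.

\begin{thm}\label{thm:main}
Let $R$ be a commutative ring with identity of characteristic zero, let $X$ be an aperiodic $\Z^d$-subshift, and let $H$ be a principal ample groupoid.
\begin{enumerate}
\item\label{it:morita} The algebras $A_R(H)$ and $A_R(G_X)$ are Morita equivalent if and only if $H$ and $G_X$ are equivalent.
\item\label{it:iso} The algebras $A_R(H)$ and $A_R(G_X)$ are isomorphic if and only if $H$ and $G_X$ are isomorphic.
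\item\label{it:conj} If $R$ is a field and $\phi:A_R(H)\to A_R(G_X)$ is an isomorphism, then there is an invertible $w\in A_R(G_X)$ such that $w\,\phi(D_R(H))\,w^{-1}=D_R(G_X)$.
\end{enumerate}
\end{thm}

Two more ingredients are required. The first converts the conclusion of Theorem~\ref{thm:bounded} into a conjugacy between corners.

\begin{prop}\label{prop:conj}
Let $G$ and $H$ be principal ample groupoids with compact unit spaces, let $e\in A_K(G)$ be an idempotent, and let $\phi:A_K(H)\to eA_K(G)e$ be an isomorphism. Suppose that one compact set $C\subseteq G$ contains the supports of all elements of $\phi(D_K(H))$. Then there are an integer $k$, a compact open set $W\subseteq\go\times\{1,\dots,k\}$, and a column $u$ and a row $v$ over $A_K(G)$, such that $vu=e$, $uv=1_W$, and
\[
f\mapsto u\,\phi(f)\,v
\]
is an isomorphism of $A_K(H)$ onto $A_K((G\times\Rr_k)|_W)$ that maps the diagonal onto the diagonal.
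\end{prop}

\begin{proof}
Choose a partition $\{U_j\}$ of $\go$ that separates $C$. Then
\begin{equation}\label{eq:compress}
1_{U_j}\phi(f)1_{U_j}\in D_K(G)\quad\text{for all $j$ and all $f\in D_K(H)$.}
\end{equation}
Put $a_j=\phi^{-1}(e1_{U_j}e)$. Choose a partition $\{V_1,\dots,V_k\}$ of $\ho$ that separates $\bigcup_j\supp a_j$, and such that each $a_j$ is constant on each $V_i$. Write $q_i=\phi(1_{V_i})$, and let $\kappa_{ij}$ be the value of $a_j$ on $V_i$. Then $q_i1_{U_j}q_i=\kappa_{ij}q_i$. Since $\sum_j\kappa_{ij}=1$, for each $i$ we can choose $j(i)$ with $\kappa_i:=\kappa_{i\,j(i)}\ne0$. Define
\[
u_i=1_{U_{j(i)}}q_i\quad\text{and}\quad v_i=\kappa_i^{-1}q_i1_{U_{j(i)}}.
\]
Then $v_iu_i=q_i$, and $u_iv_{i'}=0$ for $i\ne i'$. By \eqref{eq:compress}, the idempotent $u_iv_i$ is diagonal, so it is $1_{W_i}$ for some compact open $W_i\subseteq\go$.

Let $u$ be the column $(u_i)$, let $v$ be the row $(v_i)$, and let $W=\bigcup_iW_i\times\{i\}$. Then $vu=e$ and $uv=1_W$. So $a\mapsto uav$ is an isomorphism of $eA_K(G)e$ onto $1_WM_k(A_K(G))1_W=A_K((G\times\Rr_k)|_W)$. For $f\in D_K(H)$, the matrix $u\phi(f)v$ is diagonal, and its entries lie in $D_K(G)$ by \eqref{eq:compress}. So the image of $D_K(H)$ is contained in the diagonal. This image is maximal abelian by Lemma~\ref{lem:separate}, and hence it is the whole diagonal.
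\end{proof}

The second ingredient removes the amplification when $e=1$. The tiling argument in its proof follows Matui \cite[\S6]{Ma}.

\begin{lemma}\label{lem:cancel}
Let $X$ be an aperiodic $\Z^d$-subshift and let $W\subseteq X\times\{1,\dots,k\}$ be compact open. Suppose that $[1_W]=[1]$ in $K_0(A_K(G_X))$. Then there is a compact open bisection $S\subseteq G_X\times\Rr_k$ with $s(S)=W$ and $r(S)=X\times\{1\}$.
\end{lemma}

\begin{proof}
We use Weibel's homotopy $K$-theory $KH$. For an automorphism $\alpha$ of a $K$-algebra $B$, there is an exact sequence
\[
KH_q(B)\xrightarrow{1-\alpha_*}KH_q(B)\longrightarrow KH_q(B\rtimes_\alpha\Z)\longrightarrow KH_{q-1}(B)
\]
for every $q\in\Z$ \cite[Theorems~7.4.1 and~8.2.1]{CT}. The algebra $D=D_K(G_X)$ is a directed union of finite products of copies of $K$. So $KH_q(D)=0$ for $q<0$, and $KH_0(D)=K_0(D)=C(X,\Z)$. Applying the exact sequence $d$ times shows that $KH_0(A_K(G_X))$ is the group of coinvariants of $C(X,\Z)$.

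Let $\mu(x)$ be the number of points of $W$ above $x\in X$. By hypothesis, $\mu$ and $1$ have the same class in the coinvariants. So there are $\theta_1,\dots,\theta_d\in C(X,\Z)$ such that
\[
1-\mu(x)=\sum_{i=1}^d\big(\theta_i(x)-\theta_i((-e_i)x)\big)\quad\text{for all }x\in X.
\]
Draw $\theta_i(x)$ arrows from $x$ to $e_ix$, reversing their direction when $\theta_i(x)<0$. Then the number of arrows leaving $x$, minus the number entering $x$, is $1-\mu(x)$.

The groupoid $G_X$ is almost finite \cite[Lemma~6.3]{Ma}. That is, for each $\varepsilon>0$, it has a compact open subgroupoid containing $X$ such that every orbit $F$ of the subgroupoid has fewer than $\varepsilon|F|$ neighbours $(\pm e_i)x\notin F$ with $x\in F$. We call these orbits \emph{tiles}. The $\theta_i$ are bounded, so we can choose $\varepsilon$ small enough that at most $|F|$ arrows leave each tile $F$. Summing over $F$ gives
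\[
|F|-\#\{\text{arrows leaving }F\}+\#\{\text{arrows entering }F\}=\sum_{x\in F}\mu(x).
\]
For each tile $F$, assign distinct points of $F$ to the arrows leaving $F$. Then choose a bijection from the set consisting of the unassigned points of $F$ and the arrows entering $F$ onto the set of points of $W$ above $F$. These choices define a bijection $X\to W$: an unassigned point is mapped directly, and an assigned point is mapped to the image of its arrow.

The choices for $F$ involve only the shape of $F$ and the values of $1_W$ and the $\theta_i$ on $F$ and its neighbours. Up to translation there are finitely many possibilities for these data, and each is a clopen condition. We make the same choices for tiles with the same data. Then the bijection $X\to W$ moves points by a locally constant element of $\Z^d$, and has a locally constant second coordinate. The graph of its inverse is the required bisection.
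\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The ``if'' statements follow from Section~\ref{sec:prelims}. For the rest, note that $R\otimes\Q\ne0$, so there is a unital homomorphism from $R$ to a field $K$ of characteristic zero. Tensoring with $K$ preserves isomorphisms and surjective Morita contexts. So we may assume that $R=K$.

Suppose that $A_K(H)$ is Morita equivalent to $A_K(G_X)$. Since $A_K(G_X)$ is unital, $A_K(H)$ is generated as an ideal by finitely many elements, and hence by $1_U$ for some compact open $U\subseteq\ho$. This $U$ meets every orbit, for otherwise $1_U$ would lie in the proper ideal associated to the open invariant set that $U$ generates \cite[\S3]{CEHS}. Replacing $H$ by the equivalent groupoid $H|_U$, we may assume that $\ho$ is compact.

Now there are $n$, a full idempotent $e\in A_K(G)$ with $G:=G_X\times\Rr_n$, and an isomorphism $\phi:A_K(H)\to eA_K(G)e$. By Theorem~\ref{thm:bounded}, we can apply Proposition~\ref{prop:conj}. Lemma~\ref{lem:diag} then gives $H\cong(G\times\Rr_k)|_W$. The idempotent $1_W$ is full because it is equivalent to $e$, and so $W$ meets every orbit. Thus $H$ is equivalent to $G_X$, which proves \eqref{it:morita}.

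Next let $\phi:A_K(H)\to A_K(G_X)$ be an isomorphism. Then $\ho$ is compact, and we can apply Theorem~\ref{thm:bounded} and Proposition~\ref{prop:conj} with $n=1$ and $e=1$. Since $vu=1$ and $uv=1_W$, Lemma~\ref{lem:cancel} gives a compact open bisection $S$ from $W$ to $X\times\{1\}$. Regard $1_S$ as a row and $1_{S^{-1}}$ as a column over $A_K(G_X)$. Then $w:=1_Su$ is invertible in $A_K(G_X)$, with inverse $v1_{S^{-1}}$, and
\[
w\,\phi(D_K(H))\,w^{-1}=1_S\,A_K(W)\,1_{S^{-1}}=D_K(G_X).
\]
This proves \eqref{it:conj}, and \eqref{it:iso} follows from Lemma~\ref{lem:diag}.
\end{proof}

\section{$C^*$-algebras and Cantor minimal systems}\label{sec:apps}

In this section $K$ is a field of characteristic zero. Abrams and Tomforde conjectured that isomorphic complex Leavitt path algebras have isomorphic graph $C^*$-algebras, and made a similar conjecture for Morita equivalence \cite{AT}. Isomorphic groupoids have isomorphic reduced $C^*$-algebras, and equivalent groupoids have Morita equivalent ones. So Theorem~\ref{thm:main} gives the analogous statements for subshifts.

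\begin{cor}
Let $X$ be an aperiodic $\Z^d$-subshift and let $H$ be a second-countable principal ample groupoid. If $A_K(H)$ and $A_K(G_X)$ are isomorphic, or Morita equivalent, then so are $C^*_r(H)$ and $C^*_r(G_X)$.
\end{cor}

We can also describe the outer automorphism group of the $K$-algebra $A_K(G_X)$. Let $Z^1$ be the group of locally constant cocycles $G_X\to K^\times$, let $B^1$ be the subgroup of coboundaries, and put $H^1(G_X,K^\times)=Z^1/B^1$. The \emph{topological full group} $[[G_X]]$ consists of the compact open bisections with source and range $X$. It acts faithfully on $G_X$ by conjugation.

\begin{cor}\label{cor:out}
For every aperiodic $\Z^d$-subshift $X$,
\[
\Out(A_K(G_X))\cong H^1(G_X,K^\times)\rtimes\big(\Aut(G_X)/[[G_X]]\big).
\]
\end{cor}

\begin{proof}
By Lemma~\ref{lem:diag}, the automorphisms that preserve the diagonal form the group $Z^1\rtimes\Aut(G_X)$. This group maps onto $\Out(A_K(G_X))$ by Theorem~\ref{thm:main}\eqref{it:conj}. If an invertible element normalises the diagonal, then its support is a bisection with source and range $X$, by the argument in the proof of Lemma~\ref{lem:diag}. So the element is $f1_S$, with $f$ an invertible diagonal element and $S\in[[G_X]]$. Hence the kernel is $B^1\rtimes[[G_X]]$.
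\end{proof}

Now take $d=1$. An infinite minimal $\Z$-subshift is aperiodic, and its Steinberg algebra over $K$ is simple by \cite[Theorem~3.1]{CEHS}. Two subshifts are \emph{flip conjugate} if the shift on the first is conjugate to the shift on the second or to its inverse.

\begin{cor}\label{cor:flip}
Let $X$ and $Y$ be infinite minimal $\Z$-subshifts. Then $A_K(G_X)$ and $A_K(G_Y)$ are isomorphic as rings if and only if $X$ and $Y$ are flip conjugate.
\end{cor}

\begin{proof}
A central element is diagonal by Lemma~\ref{lem:separate}, and so it is constant by minimality. Thus a ring isomorphism restricts to an automorphism of $K$ on the centres. Applying the inverse of this automorphism to the values of functions makes the isomorphism $K$-linear. By Theorem~\ref{thm:main}, the rings are therefore isomorphic if and only if $G_X\cong G_Y$, that is, if and only if there is an orbit equivalence with continuous cocycles. By a theorem of Boyle, this is equivalent to flip conjugacy \cite[Theorem~2.4]{GPS95}.
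\end{proof}

Our two examples show how much more the Steinberg algebra sees than the $C^*$-algebra, and how few outer automorphisms it has.

\begin{ex}
Fix a Cantor minimal system, and let $\mathcal B$ be its crossed-product $C^*$-algebra. Sugisaki proved that for every real number $h>0$, the system is strongly orbit equivalent to a minimal subshift $X_h$ of entropy $h$ \cite{Su}. By \cite[Theorem~2.1]{GPS95}, $C^*(G_{X_h})\cong\mathcal B$ for all $h$. Entropy is invariant under flip conjugacy. So Corollary~\ref{cor:flip} shows that the algebras $A_\C(G_{X_h})$ form a continuum of finitely generated simple dense $*$-subalgebras of $\mathcal B$, no two of which are isomorphic as rings.
\end{ex}

\begin{ex}
Let $X$ be a Sturmian subshift. The group of coinvariants of $C(X,\Z)$ is $\Z^2$ \cite{DP}, and so $H^1(G_X,K^\times)\cong(K^\times)^2$. For a minimal $\Z$-action, $\Aut(G_X)/[[G_X]]$ is the group of homeomorphisms that conjugate the shift to itself or to its inverse, modulo powers of the shift \cite[\S5]{GPS99}. For a Sturmian subshift this group has order two, and is generated by reversal of sequences \cite{BRY}. Corollary~\ref{cor:out} now gives
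\[
\Out(A_K(G_X))\cong(K^\times)^2\rtimes\Z/2\Z.
\]
\end{ex}

\begin{rmk}
Part \eqref{it:morita} of Theorem~\ref{thm:main} remains true if we replace $G_X$ by any equivalent ample Hausdorff groupoid. Consider a tiling space of $\mathbb R^d$ that has polyhedral tiles, finite local complexity with respect to translations, and no tiling with a nonzero period. It is homeomorphic to the suspension of an aperiodic $\Z^d$-subshift \cite{SW}. So its tiling groupoid is determined up to equivalence, among principal groupoids, by its Steinberg algebra.

Some hypothesis on the isotropy of $H$ is needed in Theorem~\ref{thm:main}, because $A_K(G_X\times\Z/2\Z)\cong A_K(G_{X\sqcup X})$. We do not know whether it is enough to assume that $H$ is effective. We used characteristic zero only in Theorem~\ref{thm:bounded}, and we do not know whether that theorem holds in positive characteristic. Finite generation of $A_K(G_X)$ was essential in both Lemma~\ref{lem:duality} and Theorem~\ref{thm:bounded}, so our proof does not cover free actions that are not expansive. Nor does it apply to the groupoids of graphs with cycles, which are not principal.
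\end{rmk}

\begin{thebibliography}{99}

\bibitem{AT} G.~Abrams and M.~Tomforde, \emph{Isomorphism and Morita equivalence of graph algebras}, Trans. Amer. Math. Soc. \textbf{363} (2011), 3733--3767.

\bibitem{ABHS} P.~Ara, J.~Bosa, R.~Hazrat and A.~Sims, \emph{Reconstruction of graded groupoids from graded Steinberg algebras}, Forum Math. \textbf{29} (2017), 1023--1037.

\bibitem{ACM} G.~Arnone, G.~Corti\~nas and D.~Mukherjee, \emph{Homology of Steinberg algebras}, arXiv:2412.15112.

\bibitem{BRY} M.~Baake, J.\,A.\,G.~Roberts and R.~Yassawi, \emph{Reversing and extended symmetries of shift spaces}, Discrete Contin. Dyn. Syst. \textbf{38} (2018), 835--866.

\bibitem{BD} B.~Bilich and A.~Dor-On, \emph{Graded classification of Leavitt path algebras in terms of strong shift equivalence}, arXiv:2609.11834.

\bibitem{Br} K.\,S.~Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

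\bibitem{Ca} T.\,M.~Carlsen, \emph{$*$-isomorphism of Leavitt path algebras over $\Z$}, Adv. Math. \textbf{324} (2018), 326--335.

\bibitem{CR} T.\,M.~Carlsen and J.~Rout, \emph{Diagonal-preserving graded isomorphisms of Steinberg algebras}, Commun. Contemp. Math. \textbf{20} (2018), 1750064.

\bibitem{CGT} Y.~Choi, E.~Gardella and H.~Thiel, \emph{Rigidity results for $L^p$-operator algebras and applications}, Adv. Math. \textbf{452} (2024), 109747.

\bibitem{CEHS} L.\,O.~Clark, C.~Edie-Michell, A.~an~Huef and A.~Sims, \emph{Ideals of Steinberg algebras of strongly effective groupoids, with applications to Leavitt path algebras}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5461--5486; arXiv:1601.07238.

\bibitem{CFST} L.\,O.~Clark, C.~Farthing, A.~Sims and M.~Tomforde, \emph{A groupoid generalisation of Leavitt path algebras}, Semigroup Forum \textbf{89} (2014), 501--517.

\bibitem{CS} L.\,O.~Clark and A.~Sims, \emph{Equivalent groupoids have Morita equivalent Steinberg algebras}, J. Pure Appl. Algebra \textbf{219} (2015), 2062--2075.

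\bibitem{CT} G.~Corti\~nas and A.~Thom, \emph{Bivariant algebraic $K$-theory}, J. Reine Angew. Math. \textbf{610} (2007), 71--123.

\bibitem{DP} F.~Durand and D.~Perrin, \emph{Dimension groups and dynamical systems}, Cambridge University Press, 2022.

\bibitem{Dw} B.~Dwork, \emph{On the rationality of the zeta function of an algebraic variety}, Amer. J. Math. \textbf{82} (1960), 631--648.

\bibitem{El} G.\,A.~Elliott, \emph{On the classification of inductive limits of sequences of semisimple finite-dimensional algebras}, J. Algebra \textbf{38} (1976), 29--44.

\bibitem{GPS95} T.~Giordano, I.\,F.~Putnam and C.\,F.~Skau, \emph{Topological orbit equivalence and $C^*$-crossed products}, J. Reine Angew. Math. \textbf{469} (1995), 51--111.

\bibitem{GPS99} T.~Giordano, I.\,F.~Putnam and C.\,F.~Skau, \emph{Full groups of Cantor minimal systems}, Israel J. Math. \textbf{111} (1999), 285--320.

\bibitem{Kr} W.~Krieger, \emph{On a dimension for a class of homeomorphism groups}, Math. Ann. \textbf{252} (1980), 87--95.

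\bibitem{Lo} J.-L.~Loday, \emph{Cyclic homology}, second edition, Springer, 1998.

\bibitem{Ma} H.~Matui, \emph{Homology and topological full groups of \'etale groupoids on totally disconnected spaces}, Proc. Lond. Math. Soc. \textbf{104} (2012), 27--56.

\bibitem{Po} S.~Popa, \emph{On a class of type $\mathrm{II}_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006), 809--899.

\bibitem{PV} S.~Popa and S.~Vaes, \emph{Group measure space decomposition of $\mathrm{II}_1$ factors and $W^*$-superrigidity}, Invent. Math. \textbf{182} (2010), 371--417.

\bibitem{Re08} J.~Renault, \emph{Cartan subalgebras in $C^*$-algebras}, Irish Math. Soc. Bull. \textbf{61} (2008), 29--63.

\bibitem{SW} L.~Sadun and R.\,F.~Williams, \emph{Tiling spaces are Cantor set fiber bundles}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 307--316.

\bibitem{St10} B.~Steinberg, \emph{A groupoid approach to discrete inverse semigroup algebras}, Adv. Math. \textbf{223} (2010), 689--727.

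\bibitem{St19} B.~Steinberg, \emph{Diagonal-preserving isomorphisms of \'etale groupoid algebras}, J. Algebra \textbf{518} (2019), 412--439.

\bibitem{Su} F.~Sugisaki, \emph{On the subshift within a strong orbit equivalence class for minimal homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 971--990.

\end{thebibliography}

\end{document}
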